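\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Ray transforms and scattering rigidity on non-trapping surfaces]{Ray transforms and scattering rigidity on non-trapping surfaces with strictly convex boundary}
\author{Claude}
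\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic X-ray transform is injective on every smooth compact non-trapping surface with strictly convex boundary, and that such surfaces are determined by their scattering relation. Conjugate points are allowed, and there is no assumption of curvature, symmetry or analyticity. Injectivity holds, up to the natural gauge, for tensors of every order, with any connection and Higgs field, and for the non-Abelian transform. All the results hold for Gaussian thermostats. They are deduced from local uniqueness theorems at a strictly convex boundary point, which in turn follow from a unique continuation theorem for fibrewise holomorphic solutions of transport equations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $(N,g)$ be an oriented Riemannian surface, $E$ a vector field on $N$, and $M\subset N$ a closed domain with smooth boundary. All data are $C^\infty$. The \emph{Gaussian thermostat} of $(g,E)$ is the flow $\phi_t$ on the unit circle bundle $SN$ given by
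\[
D_t\dot\gamma=E-\langle E,\dot\gamma\rangle\dot\gamma .
\]
We denote its generator by $G$ and call its trajectories \emph{geodesics}. For $E=0$ they are the geodesics of $g$, and all our results are new already in that case. The flow is reversible: a geodesic run backwards is a geodesic.

Write $M=\{\varrho\ge0\}$ near $p\in\p M$, with $d\varrho\ne0$. We say that $M$ is \emph{strictly convex at $p$} if $(\varrho\circ\gamma)''(0)<0$ for the geodesics tangent to $\p M$ at $\gamma(0)=p$. We call $(M,g,E)$ \emph{convex and non-trapping} if $M$ is compact, connected and strictly convex at every boundary point, and every geodesic leaves $M$ in finite time.

A \emph{chord} is a geodesic segment $\gamma:[0,l]\to M$, $l>0$, which meets $\p M$ exactly at its endpoints. Its \emph{end vectors} $\dot\gamma(0),\dot\gamma(l)$ lie in $\p SM=SN|_{\p M}$. A statement holds \emph{for short chords at $p$} if it holds for all chords contained in some neighbourhood of $p$.

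A function on $SM$ has a Fourier expansion along the fibres. It has \emph{degree $\le m$} if its modes of index $|k|>m$ vanish, so degree $\le-1$ means that it is zero. The functions of degree $\le m$ are those induced by sums of symmetric tensors of orders $\le m$. A function is \emph{fibre-holomorphic} if its modes of negative index vanish.

An \emph{attenuation} is a smooth function $\A:SM\to\C^{n\times n}$ of degree $\le1$. Thus $\A(x,v)=A_x(v)+\Phi(x)$ for an arbitrary connection $A$ and Higgs field $\Phi$. For a chord $\gamma$ and $f\in C^\infty(SM;\C^n)$, solve $\dot W+\A(\dot\gamma)W=0$ with $W(0)=\Id$, and put
\[
I_\A f(\gamma)=\int_0^l W(t)^{-1}f(\dot\gamma(t))\,dt,\qquad C_\A(\gamma)=W(l).
\]
These are the attenuated and the non-Abelian ray transforms.

\subsection{Results}

\begin{theorem}\label{T1}
Let $(M,g,E)$ be convex and non-trapping, let $\A$ be an attenuation, and let $f\in C^\infty(SM;\C^n)$ have degree $\le m$, where $m\ge0$. If $I_\A f=0$, then $f=(G+\A)u$ for a smooth $u$ of degree $\le m-1$ with $u|_{\p SM}=0$.
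\end{theorem}

In particular, on every non-trapping Riemannian surface with strictly convex boundary, the geodesic X-ray transform is injective on smooth functions and on smooth solenoidal tensors of every order.

\begin{theorem}\label{T2}
Let $(M,g,E)$ be convex and non-trapping. If $C_{A+\Phi}=C_{A'+\Phi'}$, then there is $Q\in C^\infty(M;GL(n,\C))$ with $Q|_{\p M}=\Id$, $A'=Q^{-1}(d+A)Q$ and $\Phi'=Q^{-1}\Phi Q$.
\end{theorem}

Now consider two thermostats $(M_j,g_j,E_j)$ and an orientation preserving diffeomorphism $\iota:\p M_1\to\p M_2$. Let $\iota_*:\p SM_1\to\p SM_2$ be the lift of $\iota$ that preserves the oriented angle with the boundary. The thermostats have \emph{the same scattering relation} if $\iota_*$ maps the pairs of end vectors of chords of $M_1$ onto those of $M_2$.

An \emph{equivalence} is an orientation preserving diffeomorphism $\psi$ such that, for some function $\lambda$,
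\[
\psi^*g_2=e^{2\lambda}g_1,\qquad \psi^*E_2^\flat=E_1^\flat-d\lambda ,
\]
where $E_j^\flat=g_j(E_j,\cdot)$. By \eqref{G} below, equivalences are exactly the orientation preserving conformal maps that take unparametrized geodesics to geodesics. They are therefore the natural gauge of the problem.

\begin{theorem}\label{T3}
If two convex and non-trapping thermostats have the same scattering relation, then $\iota$ extends to an equivalence $\psi:M_1\to M_2$. In particular, if $E_1=E_2=0$ and $\iota$ is an isometry, then $\iota$ extends to an isometry $(M_1,g_1)\to(M_2,g_2)$.
\end{theorem}

So the class of non-trapping surfaces with strictly convex boundary is scattering rigid, and a fortiori lens rigid. These three theorems come from local ones.

\begin{theorem}\label{T4}
Let $M$ be strictly convex at $p$.
\begin{enumerate}
\item[(a)] If $f$ has degree $\le m$ and $I_\A f=0$ for short chords at $p$, then the conclusion of Theorem~\ref{T1} holds over a neighbourhood of $p$ in $M$. In particular, if $m=0$ then $f=0$ near $p$.
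\item[(b)] If $C_{A+\Phi}=C_{A'+\Phi'}$ for short chords at $p$, then the conclusion of Theorem~\ref{T2} holds near $p$.
\item[(c)] Let $M_j$ be strictly convex at $p_j$, and let $\iota$ be defined near $p_1$, with $\iota(p_1)=p_2$. If the scattering relations agree for short chords, then $\iota$ extends to an equivalence between neighbourhoods of $p_1$ in $M_1$ and of $p_2$ in $M_2$.
\end{enumerate}
\end{theorem}

The key to all of this is the following unique continuation theorem.

\begin{theorem}\label{T5}
Let $M$ be strictly convex at $p$, let $\A$ be an attenuation, and let $u$ be a $\C^n$-valued $C^{10}$ function on $SM$ over a neighbourhood of $p$. Suppose that $(G+\A)u$ has no modes of index $<-1$ and that $u$ is fibre-holomorphic over $\p M$. Then $u$ is fibre-holomorphic over a neighbourhood of $p$ in $M$.
\end{theorem}

\subsection{What was known}

\emph{Without conjugate points.} A convex and non-trapping Riemannian surface without conjugate points is called simple. On simple surfaces, injectivity on functions is due to Mukhometov \cite{Mu}, and rigidity to Pestov and Uhlmann \cite{PU}. Scalar attenuations were treated by Salo and Uhlmann \cite{SU}, tensors and unitary attenuations by Paternain, Salo and Uhlmann \cite{PSU13,PSU12}, and general attenuations by Paternain and Salo \cite{PS}. The book \cite{PSU} presents this theory. Its extensions to hyperbolic trapping \cite{Gu} and to non-convex boundaries \cite{GMT} still exclude conjugate points.

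\emph{With conjugate points.} Injectivity on convex and non-trapping surfaces was known under rotational symmetry \cite{Sh}, for piecewise constant functions \cite{ILS}, and for real-analytic surfaces and weights \cite{MST}; see the recent survey \cite{JR}. There are also lens rigidity results for analytic metrics \cite{Va}. The smooth case is a well-known open problem, even for functions and with no attenuation; see \cite{PSU} and, for a recent account, \cite{MQ}. One difficulty is that conjugate points destroy stability in Sobolev spaces \cite{MSU}. Accordingly, our theorems assert uniqueness only.

\emph{Local results.} In dimension at least three, local uniqueness and its global consequences under a convex foliation condition were proved by Uhlmann and Vasy \cite{UV}, by Paternain, Salo, Uhlmann and Zhou \cite{PSUZ}, and by Stefanov, Uhlmann and Vasy \cite{SUV}. The ellipticity used there fails in dimension two. In fact Boman \cite{Bo} showed that local injectivity is false for straight lines in the plane with a general smooth positive weight. Theorem~\ref{T4}(a) shows that this cannot happen for weights that come from attenuations.

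\emph{Thermostats.} Assylbekov and Dairbekov \cite{AD} treated functions and $1$-forms without attenuation or conjugate points. Assylbekov and Zhou \cite{AZ} treated tensors under a curvature condition. Assylbekov and Rea \cite[Theorems 1.3 and 5.2]{AR} proved Theorems~\ref{T1} and~\ref{T2} when the thermostat curvature $K-\operatorname{div}E$ is negative. Their paper was the starting point of this one.

\subsection{Method}
Fibre-holomorphic first integrals are holomorphic functions on the transport twistor space of Bohr and Paternain \cite{BP}. In Section~\ref{S3} we construct two such functions locally, close to those of the Euclidean plane. For geodesic flows, maps of this kind were constructed by Bohr, Monard and Paternain \cite{BMP}. We give a direct proof that covers thermostats and attenuations.

Section~\ref{S4} proves Theorem~\ref{T5} by analytic continuation in twistor space. A geodesic tangent to $\p M$ lies outside $M$ both before and after the tangency. This gives an edge-of-the-wedge configuration, and hence a holomorphic extension near the tangent directions. The extension then propagates along the rest of the fibre. Both steps have models in CR geometry \cite{AH,HT,Tu}, and we derive them from the approximation formula of Baouendi and Treves \cite{BT}.

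In the nonlinear problem we recover the conformal structure from first integrals, following an idea of \cite{PU}. We then use the rigidity of holomorphic discs with totally real boundary, in the spirit of LeBrun and Mason \cite{LM}. The passage from local to global is layer stripping, as in \cite{UV}. For Riemannian surfaces a convex foliation is provided by \cite{BGL}. We use instead an elementary convex hull argument that also applies to thermostats.

\section{Preliminaries}

Take isothermal coordinates $z=x_1+ix_2$ centred at $p$, with $g=e^{2\varphi}|dz|^2$. Describe a unit vector by its direction $\om=e^{i\theta}$, and write $\p=\p_z$, $\db=\p_{\bar z}$. Then
\begin{equation}\label{G}
e^{\varphi}G=\om\p+\bar\om\db+b\,\p_\theta,\qquad b=(d\varphi+E^\flat)(-\sin\theta\,\p_1+\cos\theta\,\p_2).
\end{equation}
In local arguments we multiply $G$, $\A$ and $f$ by $e^\varphi$, so that $G$ denotes the right side of \eqref{G}. We extend $\A$ smoothly across $\p M$. Fourier series are written $u=\sum\hat u_k(x)\om^k$, and $\Pi$ is the projection onto the modes $k\ge0$. The function $b$ has only the modes $\pm1$. Hence the operator
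\[
L=\om(G+\A)
\]
preserves fibre-holomorphic functions. A \emph{first integral} is a solution of $Gh=0$.

Let $\D$ be the open unit disc, $U$ the coordinate patch, and $Z=U\times\overline\D$. A function on an open subset of $U\times\D$ is \emph{$Z$-holomorphic} if it is $C^1$ and is annihilated by the two independent complex vector fields
\[
\p_{\bar\om}\qquad\text{and}\qquad \om^2\p+\db+i\om(\hat b_{-1}+\hat b_1\om^2)\p_\om .
\]
A fibre-holomorphic $C^1$ first integral $h$ extends continuously to $Z$, by $\sum\hat h_k\om^k$ for $|\om|<1$. Comparing coefficients with those of $\om Gh=0$ shows that the extension is $Z$-holomorphic. We denote it by $h$ too. Taking $\om=0$ gives
\begin{equation}\label{zero}
\db\,h(\cdot,0)=0.
\end{equation}
The differentials of $Z$-holomorphic functions lie in a complex bundle of rank two, so any three such functions satisfy
\begin{equation}\label{three}
dh_1\wedge dh_2\wedge dh_3=0 .
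\end{equation}
The same identity holds on $SU$ for any three first integrals.

We need a local form of the fold lemma of \cite{PU}.

\begin{lemma}\label{fold}
Let $M$ be strictly convex at $p$ and let $v\in S_pN$. Let $w$ be a smooth function on $\p SM$ near $v$ that takes equal values at the two end vectors of short chords. Then $w$ extends to a smooth first integral near $v$, and the extension is unique on $SM$ near $v$.
\end{lemma}

\begin{proof}
If $v$ is transversal to $\p M$, then $G$ is transversal to $\p SM$ and the claim is clear. Otherwise take flow box coordinates $(t,y_1,y_2)$ at $v$. At $v$ we have $\p_t\varrho=0$, $\p_t^2\varrho<0$ and $d\varrho\ne0$. By the Morse lemma with parameters, we may change coordinates so that $\varrho=y_1-t^2$ and the orbits are still the $t$-lines. Then $(t,y_2)$ are coordinates on $\p SM$, and $w$ is even in $t$. By Whitney's theorem \cite{Wh}, $w=\tilde w(t^2,y_2)$ with $\tilde w$ smooth. The extension is $\tilde w(y_1,y_2)$.
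\end{proof}

If $w$ is given near all of $S_pN$, these extensions patch to a unique first integral over $M$ near $p$. The normal forms in the proof also show the following fact.
\begin{equation}\label{reach}
\parbox{0.85\textwidth}{Every vector of $SM$ close to $S_pN$ is joined to $\p SM$ by a short piece of orbit in $SM$, and a slightly longer piece reaches a point over $N\setminus M$.}
\end{equation}

\section{Local fibre-holomorphic solutions}\label{S3}

After cutting off the coefficients in $x$, we regard $G$ and $\A$ as defined on $\T^3=\T^2_x\times S^1_\theta$, where $\T=\R/2\pi\mathbb Z$. Let $B_r=\{|x|<r\}$. We write $\|\cdot\|_k$ for the $H^k$ norm and $\|\cdot\|=\|\cdot\|_0$.

\begin{proposition}\label{solve}
Let $L_\eps=\om(G_\eps+\A_\eps)$, $0\le\eps\le1$, be operators of the above form whose coefficients depend continuously on $\eps$ in $C^\infty(\T^3)$. For every integer $k\ge0$ there are $r,C>0$ with the following property. For every $\eps$ and every fibre-holomorphic $f\in H^k(\T^3;\C^n)$ there is a fibre-holomorphic $F$ such that
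\[
L_\eps F=f\ \text{ over }B_r,\qquad \|F\|_k\le C\|f\|_k .
\]
\end{proposition}

\begin{proof}
We prove an estimate for the adjoint. Constants are uniform in $\eps$, which we mostly omit. Put $T=\Pi\bar\om G$ and $\Lambda=(1-\Delta_x-\p_\theta^2)^{1/2}$. Note that $\Lambda$ commutes with $\Pi$. For smooth fibre-holomorphic $w$,
\begin{equation}\label{split}
Gw=\om Tw+e,\qquad e=\bar\om\,\db\hat w_0+\big(\db\hat w_1+i\hat b_{-1}\hat w_1\big).
\end{equation}

\emph{Step 1: the two lowest modes.} The operator $Y=\bar\om\db-\om\p$ is symmetric. So $J=\Lambda^{-1}Y$ is a scalar pseudodifferential operator of order $0$, and $J-J^*$ has order $-1$. Hence
\[
J^*G+G^*J=(J^*-J)G+[J,G]-(\p_\theta b)J
\]
has order $0$, and $|\Re(Gw,Jw)|\le C\|w\|^2$. By \eqref{split},
\[
\Re(e,Jw)\le C(\|Tw\|+\|w\|)\|w\|.
\]
The modes $-1$ and $0$ of $Jw$ are $(2-\Delta_x)^{-1/2}\db\hat w_0$ and $(1-\Delta_x)^{-1/2}\db\hat w_1$. Since $\db$ is elliptic on $\T^2$, we obtain
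\begin{equation}\label{half}
\|\hat w_0\|_{1/2}^2+\|\hat w_1\|_{1/2}^2\le C(\|Tw\|+\|w\|)\|w\|.
\end{equation}

\emph{Step 2: an $L^2$ estimate.} Suppose in addition that $w$ is supported over $B_r$, with $r$ small. Let
\[
\mu=x_1\cos\theta+x_2\sin\theta=\tfrac12(z\bar\om+\bar z\om).
\]
Over $B_r$ we have $\mu=O(r)$ and $G\mu=1+O(r)$. Integration by parts gives
\[
-2\Re(Gw,\mu w)\ge(1-Cr)\|w\|^2 .
\]
The modes $-1$ and $0$ of $\mu w$ are $z\hat w_0/2$ and $z\hat w_1/2$. So \eqref{split} yields
\[
\|w\|^2\le Cr(\|Tw\|+\|w\|)\|w\|+C\sum_{j=0,1}\|\hat w_j\|_{1/2}\|z\hat w_j\|_{1/2}.
\]
Fix $\chi_0\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Multiplication by $z\chi_0(x/r)$ has norm $O(r)$ on $L^2(\T^2)$. It has norm $O(r^{1/2})$ on $H^1(\T^2)$, because $\|a\|_{L^2(B_{2r})}\le Cr^{1/2}\|a\|_{L^4}\le Cr^{1/2}\|a\|_1$. By interpolation, $\|z\hat w_j\|_{1/2}\le Cr^{1/2}\|\hat w_j\|_{1/2}$. Using \eqref{half} and absorbing, we get for small $r$
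\begin{equation}\label{L2}
\|w\|\le Cr^{1/2}\|Tw\| .
\end{equation}

\emph{Step 3: negative norms.} Let $r_1$ be small and let $\chi\in C_c^\infty(B_{r_1})$ equal $1$ on $B_{r_1/2}$. Let $v$ be smooth, fibre-holomorphic and supported over $B_{r_1/4}$. We apply \eqref{L2} to $w=\chi\Lambda^{-k}v$, for which
\[
Tw=\Lambda^{-k}Tv+\Pi[\bar\om G,\Lambda^{-k}]v-T(1-\chi)\Lambda^{-k}v .
\]
The commutator has order $-k$, the operator $(1-\chi)\Lambda^{-k}$ is smoothing on such $v$, and $L^*+\bar\om G$ has order $0$. Thus
\[
\|v\|_{-k}\le Cr_1^{1/2}\big(\|\Pi L^*v\|_{-k}+\|v\|_{-k}\big)+C(r_1)\|v\|_{-k-1},
\]
where the first constant does not depend on $r_1$. Fixing $r_1$ small gives
\begin{equation}\label{neg}
\|v\|_{-k}\le C\big(\|\Pi L^*v\|_{-k}+\|v\|_{-k-1}\big).
\end{equation}

We claim that for some $r,C>0$, all $\eps$, and all smooth fibre-holomorphic $v$ supported over $B_r$,
\begin{equation}\label{apriori}
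\|v\|_{-k}\le C\|\Pi L_\eps^*v\|_{-k}.
\end{equation}
If not, there are $\eps_j\to\eps$ and $v_j$ supported over $B_{1/j}$ with $\|v_j\|_{-k}=1$ and $\|\Pi L_{\eps_j}^*v_j\|_{-k}\to0$. A subsequence converges in $H^{-k-1}$ to a fibre-holomorphic $v\in H^{-k}$. It is supported over $x=0$, satisfies $\Pi L_\eps^*v=0$, and is nonzero by \eqref{neg}.

Each $\hat v_j$ is a polynomial in $(\p,\db)$, of degree at most $k$, applied to the Dirac mass at $0$. Let $d$ be the largest degree that occurs, and let $P_j(\xi,\eta)$ be the homogeneous part of degree $d$ of the $j$th polynomial. For $j\ge0$, the $j$th mode of $-L_\eps^*v$ is $\p\hat v_j+\db\hat v_{j+2}$ plus finitely many terms without $x$-derivatives. Hence $\xi P_j+\eta P_{j+2}=0$. Iterating, $\xi^lP_j=(-\eta)^lP_{j+2l}$, so $P_j$ is divisible by $\eta^l$ for every $l$. Thus every $P_j$ is zero. This contradiction proves \eqref{apriori}.

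\emph{Step 4: duality.} By \eqref{apriori}, the functional $\Pi L^*v\mapsto(v,f)$ is well defined on a subspace of $\Pi H^{-k}$, with norm at most $C\|f\|_k$. By the Hahn--Banach theorem it is represented by some $F\in\Pi H^k$ with $\|F\|_k\le C\|f\|_k$. Then $(v,LF-f)=0$ for all smooth fibre-holomorphic $v$ supported over $B_r$. Since $LF-f$ is fibre-holomorphic, it vanishes over $B_r$.
\end{proof}

Substituting $\eps x$ for $x$ and multiplying by $\eps$ turns $G$ and $\A$ into
\[
G_\eps=\om\p+\bar\om\db+\eps b(\eps x,\theta)\p_\theta,\qquad \A_\eps=\eps\A(\eps x,\theta).
\]
We call the new coordinates the \emph{$\eps$-coordinates}. The Euclidean operator $G_0$ has the pair of fibre-holomorphic first integrals
\[
\beta^0=(\om,\ z-\om^2\bar z).
\]

\begin{corollary}\label{beta}
\begin{enumerate}
\item[(i)] For small $\eps$ there is a pair $\beta^\eps=(\beta^\eps_1,\beta^\eps_2)$ of fibre-holomorphic first integrals of $G_\eps$ over $B_2$ such that $\beta^\eps\to\beta^0$ in $C^{10}(B_2\times\overline\D)$ as $\eps\to0$. Moreover $\beta^\eps_1$ is odd and $\beta^\eps_2$ is even in $\om$.
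\item[(ii)] Over a neighbourhood of $p$ there is an invertible $C^{10}$ matrix function $\Psi$ such that $(G+\A)\Psi=0$ and both $\Psi$ and $\Psi^{-1}$ are fibre-holomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
By the Cauchy--Schwarz inequality for Fourier series, the $H^{12}(\T^3)$ norm of a fibre-holomorphic function controls the $C^{10}(\T^2\times\overline\D)$ norm of its extension.

After a cutoff in $x$, the function $\om G_\eps\beta^0$ is fibre-holomorphic and $O(\eps)$ in $H^{12}$. Proposition~\ref{solve} gives a correction of size $O(\eps)$ that turns $\beta^0$ into a first integral over a fixed ball $B_r$. A further fixed dilation, with the second component multiplied by $2/r$, replaces $B_r$ by $B_2$. The map $\om\mapsto-\om$ sends $G_\eps$ to $-G_\eps$, so we may replace the two components by their odd and even parts respectively. This proves (i).

In the same way, $L_\eps\Id=\om\A_\eps=O(\eps)$ gives a solution $\Psi=\Id+O(\eps)$ on $B_r\times\overline\D$. For small $\eps$ it is invertible there, which proves (ii).
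\end{proof}

\section{Unique continuation}\label{S4}

For $\zeta\in\C^2$ write $[\zeta]^2=\zeta_1^2+\zeta_2^2$, so that $\Re[\zeta]^2=|\Re\zeta|^2-|\Im\zeta|^2$. Let $\Delta$ be the closed unit disc in $\R^2$. The next lemma is the Baouendi--Treves formula \cite{BT} in the form we need.

\begin{lemma}\label{BT}
Let $\Gamma\in C^2(\Delta\times[0,1];\C^2)$ and $H\in C(\Delta\times[0,1])$ be functions of $(y,\nu)$. Assume that for $0<\nu<1$ the function $H$ is $C^1$ and $dH\wedge d\Gamma_1\wedge d\Gamma_2=0$. Assume also that
\begin{equation}\label{close}
|\Gamma(y,\nu)-y|\le\tfrac1{20},\qquad \|\p_y\Gamma(y,\nu)-\Id\|\le\tfrac1{20}.
\end{equation}
Define entire functions, which depend only on the data at $\nu=0$, by
\[
H_\tau(\zeta)=\frac\tau\pi\int_{\Delta\times\{0\}}e^{-\tau[\zeta-\Gamma]^2}H\,d\Gamma_1\wedge d\Gamma_2 .
\]
Then $H_\tau\circ\Gamma\to H$ uniformly on $\{|y|\le1/2\}\times[0,1]$ as $\tau\to\infty$. The convergence is uniform over families of such pairs $(\Gamma,H)$ that are compact in $C^1\times C^0$.
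\end{lemma}

\begin{proof}
Let $\zeta=\Gamma(y,\nu)$ with $|y|\le1/2$. The integrand is a closed form on $\Delta\times(0,1)$ and is continuous up to the ends. By Stokes' theorem, $H_\tau(\zeta)$ is the sum of its integrals over $\Delta\times\{\nu\}$ and over $\p\Delta\times[0,\nu]$, suitably oriented.

On the second set, $\Re[\zeta-\Gamma]^2\ge(2/5)^2-(1/10)^2>0$, so that integral tends to zero. On the first set, $\Re[\zeta-\Gamma(y',\nu)]^2\ge\frac9{10}|y-y'|^2$. Substitute $y'=y+\xi/\sqrt\tau$. By dominated convergence the integral tends to
\[
H(y,\nu)\,\frac{\det P}{\pi}\int_{\R^2}e^{-[P\xi]^2}d\xi,\qquad P=\p_y\Gamma(y,\nu).
\]
The factor multiplying $H(y,\nu)$ equals $1$ for real $P$ near $\Id$. By analytic continuation it equals $1$ whenever $\|P-\Id\|\le1/20$. All the errors are controlled by bounds and moduli of continuity for $H$ and $d\Gamma$, which gives the uniformity.
\end{proof}

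\begin{proposition}\label{core}
Let $M$ be strictly convex at $p$, and let $h$ be a $C^1$ first integral over a neighbourhood of $p$ in $N$. If $h$ is fibre-holomorphic over the complement of $M$, then $h$ is fibre-holomorphic over a neighbourhood of $p$.
\end{proposition}

\begin{proof}
Choose the coordinates so that $\p M$ is tangent to the $x_1$-axis at $p=0$ and $\p_2$ points into $M$. So far $h$ is defined at the points of $Z$ with $|\om|=1$ and at those with $x\notin M$.

\medskip
\emph{Step 1: extension near the tangent directions.} We show that $h$ extends continuously to neighbourhoods of $(0,1)$ and $(0,-1)$ in $Z$, and that the extension is $Z$-holomorphic for $|\om|<1$. The argument is the same at both points, so we consider $(0,1)$.

The slope $s=\tan\theta=i(1-\om^2)/(1+\om^2)$ is a holomorphic coordinate near $\om=1$, in which $\overline\D$ is given by $\Im s\ge0$. The geodesics close to the tangent geodesic are graphs $x_2=X(x_1,y)$, where $y\in\R^2$ is small and $X(t,y)=y_1+ty_2+O(t^2)$. Introduce coordinates $(t,y,\rho)$, $\rho\ge0$, on $Z$ near $(0,1)$ by
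\[
x=(t,X(t,y)),\qquad s=\p_tX(t,y)+i\rho .
\]
On $\rho=0$, first integrals are independent of $t$.

Let $\beta$ be the map $\beta^\eps$ of Corollary~\ref{beta} for one small $\eps$, written in the present coordinates. The complex matrix $\p_y\beta(0)$ is invertible, since this is so for $\beta^0$. After composing with a complex affine map, we may assume that $\beta(0)=0$ and $\p_y\beta(0)=\Id$. The Cauchy--Riemann equation in $s$ then gives
\begin{equation}\label{taylor}
\beta(t,y,\rho)=y+i\rho\,m(t)+O(|y|^2+\rho^2).
\end{equation}
Here $m(t)\in\R^2$ is the derivative of $y$ with respect to the real slope $s$ at fixed $x$, evaluated at $y=0$. Thus $m(t)=(-t+O(t^2),\,1+O(t))$.

Fix a small $a>0$ such that, for $|t|\le a$, we have $m_2(t)\ge1/2$ and the vectors $m(t),m'(t)$ are independent. By strict convexity we may also assume that both points $(\pm a,X(\pm a,0))$ lie outside $M$. For $|t|\le a$ and $(y,\rho)$ small, we make three observations.

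First, $\p_t\beta$ vanishes on $\rho=0$. So, as $(y,\rho)\to0$,
\[
\p_y\beta=\Id+o(1),\qquad \p_\rho\beta=im(t)+o(1),\qquad \p_t\beta=\rho\,(im'(t)+o(1)).
\]
Hence $\beta$ is a local diffeomorphism into $\C^2$ where $\rho>0$.

Second, \eqref{taylor} gives $\Im\beta_2\ge\rho/2-C(|y|^2+\rho^2)$ and $\Re[\beta]^2\ge|y|^2/2-C\rho^2$. With $\kappa=2C+2$, the function $\Xi=\beta_2+i\kappa[\beta]^2$ therefore satisfies
\begin{equation}\label{peak}
\Im\Xi\ge|y|^2+\rho/4 .
\end{equation}

Third, for small $r>0$, Lemma~\ref{BT} applies to each of the two pairs
\[
\Gamma(y,\nu)=r^{-1}\beta(\pm a,ry,r^2\nu),\qquad H(y,\nu)=h(\pm a,ry,r^2\nu).
\]
Indeed, the base points lie outside $M$, so \eqref{three} holds, and the quantities in \eqref{close} are $O(r)$. The two pairs coincide at $\nu=0$, because $\beta$ and $h$ are first integrals. They therefore define the \emph{same} entire functions $H_\tau$.

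Put $h_\tau=H_\tau(\beta/r)$ and consider the box
\[
\mathcal B=\{|t|\le a,\ |y|\le r/2,\ 0\le\rho\le r^2\}.
\]
We have shown that $h_\tau\to h$ uniformly on the faces $t=\pm a$. The same is true on the face $\rho=0$, where both functions are independent of $t$. Let $\Sigma$ be the union of these three faces. On the rest of $\p\mathcal B$ we have $\Im\Xi\ge r^2/4$, by \eqref{peak}.

Let $q\in\inte\mathcal B$ satisfy $\Im\Xi(q)<r^2/4$, and let $\mathcal C=\{\Xi=\Xi(q)\}\cap\inte\mathcal B$. The map $\beta$ identifies $\mathcal C$ locally with a level curve of $\zeta_2+i\kappa[\zeta]^2$ near the origin of $\C^2$. So $\mathcal C$ is a Riemann surface on which $\beta_1$ is a local coordinate and each $h_\tau$ is holomorphic. In particular $\mathcal C$ has no compact component. Its closure meets $\p\mathcal B$ only in $\Sigma$. The maximum principle gives
\[
|h_\tau(q)-h_{\tau'}(q)|\le\sup_\Sigma|h_\tau-h_{\tau'}| .
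\]
Thus $h_\tau$ converges uniformly on $\mathcal B\cap\{\Im\Xi<r^2/4\}$, which is a neighbourhood of $(0,1)$ in $Z$.

The limit is continuous and equals $h$ on $\rho=0$. Where $\rho>0$ it is locally a holomorphic function of $\beta$, so it is $Z$-holomorphic. Restrict it to the product of a neighbourhood of $x=0$ and a half-disc in $s$. For $x\notin M$ it agrees with the extension already defined, since both are holomorphic in $s$ and they agree for real $s$. This completes Step~1.

\medskip
\emph{Step 2: extension to the whole fibre.} The function
\[
\sigma(\om)=\log\Big(i\,\frac{1+\om}{1-\om}\Big)
\]
maps $\overline\D\setminus\{\pm1\}$ onto the strip $0\le\Im\sigma\le\pi$. We use it as the fibre coordinate. By Step~1 there are $\ell>0$ and a neighbourhood $U$ of $0$ such that $h$ is defined and continuous near the set
\[
\Omega=\{(x,\sigma): x\in U\setminus M\}\cup\{(x,\sigma):x\in U,\ |\Re\sigma|\ge\ell\}\subset Z,
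\]
and is $Z$-holomorphic there for $0<\Im\sigma<\pi$.

Put $R=100(\ell+3)$. We shall choose a small $\eta>0$ depending on $\ell$, and then a small $\eps$ depending on $\eta$. We work in the $\eps$-coordinates, which does not affect $\sigma$ or $\ell$. For small $\eps$ the ball $B_2$ lies in $U$, and the segment $\{|x_1|\le1,\ x_2=-\eta\}$ lies outside $M$.

On $B_2\times\{|\Re\sigma|\le R\}$ consider
\[
\Gamma^\eps=\Big(\frac{\beta^\eps_2}{1-(\beta^\eps_1)^2},\ \frac{\sigma(\beta^\eps_1)}R\Big).
\]
This is well defined for small $\eps$, because $\sigma$ continues holomorphically across the unit circle away from $\pm1$. Its components are $Z$-holomorphic, and they are first integrals on $|\om|=1$. As $\eps\to0$, it converges in $C^2$ to
\[
\Gamma^0=\Big(x_1+i\,\frac{1+\om^2}{1-\om^2}\,x_2,\ \frac\sigma R\Big).
\]

Fix a smooth $\chi:\R\to[0,1]$ with $\chi(t)=0$ for $|t|\le\ell$ and $\chi(t)=1$ for $|t|\ge\ell+1$. For parameters $c\in[0,\pi]$ and $d\in[0,2\eta]$, map $\Delta\times[0,1]$ into $Z$ by
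\begin{equation}\label{contour}
x=\big(y_1,\ -\eta+\nu d\,\chi(Ry_2)\big),\qquad \sigma=Ry_2+i\nu c .
\end{equation}
The image lies in $\Omega$, and the map at $\nu=0$ does not depend on $(c,d)$.

For the pullback of $\Gamma^0$ by \eqref{contour}, the quantities in \eqref{close} are at most $\pi/R+C_R\eta$. This is less than $1/40$ if $\eta$ is small. So the pullback of $\Gamma^\eps$ satisfies \eqref{close} for small $\eps$. By \eqref{three}, Lemma~\ref{BT} applies to the pullbacks of $\Gamma^\eps$ and $h$, with entire functions $H_\tau$ that do not depend on $(c,d)$. Now put $h_\tau=H_\tau\circ\Gamma^\eps$. Taking $\nu=1$, we find that $h_\tau\to h$ uniformly on both of the sets
\begin{align*}
\Omega_1&=\{|x_1|\le1/4,\ x_2=-\eta,\ |\Re\sigma|\le\ell+3\},\\
\Omega_2&=\{x\in B_\eta,\ \ell+1\le|\Re\sigma|\le\ell+2\}.
\end{align*}

Fix $x\in B_\eta$, and consider the rectangle $\{|\Re\sigma|\le\ell+2,\ 0\le\Im\sigma\le\pi\}$ in the fibre over $x$. Its vertical sides lie in $\Omega_2$. Its horizontal sides consist of unit vectors whose angle with the $x_1$-axis is bounded below in terms of $\ell$. If $\eta$ is small, the straight lines through these vectors meet $x_2=-\eta$ at points with $|x_1|\le1/8$. If $\eps$ is then small, their $G_\eps$-orbits reach $\Omega_1$ while staying over $B_1$, with $|\Re\sigma|\le\ell+3$. These choices are uniform in $x\in B_\eta$. Both $h_\tau$ and $h$ are constant along the orbits. Hence $h_\tau(x,\cdot)\to h(x,\cdot)$ uniformly on the whole boundary of the rectangle.

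By the maximum principle, $h_\tau(x,\cdot)$ converges uniformly on the rectangle. The limit is holomorphic inside, and it equals $h(x,\cdot)$ on the horizontal sides and for $\ell+1\le|\Re\sigma|\le\ell+2$. Together with the extension from Step~1, it gives a continuous extension of $h(x,\cdot)$ to $\overline\D$ that is holomorphic in $\D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
The hypothesis on $(G+\A)u$ says that $Lu$ is fibre-holomorphic. In coordinates $(t,\varrho)$ on the base,
\[
L=(\alpha\om^2+\bar\alpha)\p_\varrho+L',\qquad\alpha=\p\varrho\ne0,
\]
where $L'$ differentiates only in $t$ and $\theta$ and has fibre-holomorphic coefficients.

If $w\in L^2(S^1)$ and $(\alpha\om^2+\bar\alpha)w$ has no negative modes, then $|\hat w_{k-2}|=|\hat w_k|$ for all $k<0$. Since the coefficients tend to zero, $w$ has no negative modes. Now apply $\p_\varrho^{j}$ to $Lu$ and restrict to $\varrho=0$. By induction on $j$, this observation shows that $\p_\varrho^ju$ is fibre-holomorphic over $\p M$ for $j\le5$.

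It follows that the function $v$, equal to $(1-\Pi)u$ over $M$ and to zero elsewhere, is $C^5$ over a full neighbourhood of $p$. Over $M$ we have $Lv=Lu-L\Pi u$. So $Lv$ is a fibre-holomorphic $C^4$ function. By Proposition~\ref{solve} there is a fibre-holomorphic $F\in H^4\subset C^1$ with $LF=Lv$ near $p$.

With $\Psi$ from Corollary~\ref{beta}, the function $h=\Psi^{-1}(v-F)$ is a $C^1$ first integral. It is fibre-holomorphic outside $M$, where $v=0$. By Proposition~\ref{core}, applied to each component, $h$ is fibre-holomorphic near $p$. Hence so is $v=F+\Psi h$. As $v$ has only negative modes, it vanishes near $p$.
\end{proof}

\begin{corollary}\label{degree}
Let $M$ be strictly convex at $p$, let $m\ge0$, and let $u$ be smooth over $M$ near $p$. Suppose that $(G+\A)u$ has degree $\le m$ and that $u$ has degree $\le m-1$ over $\p M$. Then $u$ has degree $\le m-1$ over a neighbourhood of $p$ in $M$.
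\end{corollary}

\begin{proof}
The function $\A-i(m-1)b\Id$ is an attenuation, and
\[
\big(G+\A-i(m-1)b\big)(\om^{m-1}u)=\om^{m-1}(G+\A)u .
\]
Theorem~\ref{T5} applied to $\om^{m-1}u$ shows that $\hat u_k=0$ near $p$ for $k<1-m$. The same argument for $\bar u$ and $\bar\A$ gives $\hat u_k=0$ for $k>m-1$.
\end{proof}

\section{The local theorems}

\begin{proof}[Proof of Theorem~\ref{T4}(a)]
Extend $f$ smoothly across $\p M$. The hypersurface $x_1\cos\theta+x_2\sin\theta=0$ contains $S_pN$ and is transversal to $G$ there. Solving ordinary differential equations from it, we find near $S_pN$ a smooth invertible matrix $W$ and a smooth vector $a$ with
\[
(G+\A)W=0,\qquad (G+\A)a=f .
\]
Then $G(W^{-1}a)=W^{-1}f$. So the hypothesis says that $W^{-1}a$ takes equal values at the end vectors of short chords. By Lemma~\ref{fold}, there is a smooth first integral $h$ over $M$ near $p$ that equals $W^{-1}a$ on $\p SM$. The function $u=a-Wh$ satisfies $(G+\A)u=f$ and vanishes on $\p SM$. By Corollary~\ref{degree}, it has degree $\le m-1$ near $p$.
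\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(b)]
We use the usual pseudolinearization \cite{PSU12,AR}. Put $\A=A+\Phi$ and $\A'=A'+\Phi'$. Define an attenuation on $\C^{n\times n}$ by $\mathcal EV=\A V-V\A'$. Let $W$ and $W'$ be the fundamental solutions for $\A$ and $\A'$ along a chord. Then $V=WW'^{-1}-\Id$ solves $\dot V+\mathcal EV=\A'-\A$, and by hypothesis it vanishes at both ends. So $I_{\mathcal E}(\A'-\A)=0$.

By part (a) with $m=1$, we have $\A'-\A=(G+\mathcal E)u$, where $u$ depends only on $x$ and vanishes on $\p M$. The matrix $Q=\Id+u$ satisfies $GQ+\A Q=Q\A'$. It is invertible, because $\det Q$ solves a homogeneous linear equation along geodesics and equals $1$ on $\p M$. Separating odd and even parts in $v$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(c)]
Use $\eps$-coordinates at $p_2$, and let $\beta=\beta^\eps$ be given by Corollary~\ref{beta} for the second thermostat. We view $\beta$ as a map from the three-dimensional circle bundle to $\C^2$.

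At $(0,\om)$ the real differential of $\beta^0$ has rank two and range $i\om\R^2$. The differential of $\beta$ kills $G_2$. So we can fix $\eps$ so small that $\ker d\beta=\R G_2$ near $S_{p_2}N_2$, and that the range $T_\om$ of $d\beta(0,\om)$ satisfies
\begin{equation}\label{tangent}
|\Re(\bar\om\zeta)|\le|\zeta|/4\qquad\text{for all }\zeta\in T_\om .
\end{equation}
By \eqref{zero}, and since $\beta_2^0(\cdot,0)=z$, we may also assume that $\beta_2(\cdot,0)$ is a holomorphic coordinate near $p_2$.

\emph{Transferring $\beta$.} Near any vector of $S_{p_2}N_2$ we can write $\beta=B\circ y$. Here $y$ is a pair of smooth real first integrals given by a flow box, and $B$ is a $C^{10}$ immersion of an open subset of $\R^2$. By hypothesis and Lemma~\ref{fold}, $y\circ\iota_*$ extends to a pair $\tilde y$ of smooth first integrals of $G_1$. The functions $B\circ\tilde y$ patch to a $C^{10}$ first integral $h=(h_1,h_2)$ over $M_1$ near $p_1$, with
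\[
h=\beta\circ\iota_*\quad\text{on }\p SM_1 .
\]
On each fibre $\iota_*$ is a rotation. So $h$ is fibre-holomorphic over $\p M_1$, and by Theorem~\ref{T5} it is fibre-holomorphic near $p_1$. A first integral is determined near $p_1$ by its boundary values. Hence, by reversibility, $h_1$ is odd and $h_2$ is even in $\om$.

\emph{The conformal structure.} By \eqref{zero}, the map
\[
\psi=\beta_2(\cdot,0)^{-1}\circ h_2(\cdot,0)
\]
is holomorphic on $M_1$ near $p_1$. It equals $\iota$ on $\p M_1$, so it is smooth up to the boundary by elliptic regularity. Since $\iota$ is an orientation preserving diffeomorphism, $\psi$ is a conformal diffeomorphism onto a neighbourhood of $p_2$ in $M_2$. Its action on directions over $\p M_1$ is $\iota_*$.

Identify the two surfaces by $\psi$. Now $G_1$ and $G_2$ both have the form \eqref{G} in the same coordinates, and
\[
h(0,\om)=\beta(0,\om),\qquad h_2(x,0)=\beta_2(x,0).
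\]
By \eqref{G}, it remains to prove that $G_1=G_2$ near $0$.

\emph{Rigidity of the discs.} Since $\p_\om\beta_1(0,0)$ is close to $1$, the implicit function theorem gives a real $C^1$ function $\alpha(x)$ with $\alpha(0)=0$ and
\[
\Im\big(\p_\om h_1(x,0)-e^{i\alpha(x)}\p_\om\beta_1(x,0)\big)=0 .
\]
For $x\in M_2$ near $0$ put
\[
q(\om)=\om^{-1}\big(h(x,\om)-\beta(x,e^{i\alpha(x)}\om)\big).
\]
The first component of the difference in brackets is odd. The second is even and vanishes at $\om=0$. So $q$ is holomorphic in $\D$, and $q(0)\in\R^2$ by the choice of $\alpha$. The mean value property of $[q]^2$ gives
\begin{equation}\label{mean}
\int_{S^1}\big(|\Re q|^2-|\Im q|^2\big)\,d\theta=2\pi[q(0)]^2\ge0 .
\end{equation}

On the other hand, for $|\om|=1$ we have $\om q(\om)=B(y')-B(y'')$, where $y'$ and $y''$ both tend to $y(0,\om)$ as $x\to0$. Since $B$ is an immersion, the distance from $\om q(\om)$ to $T_\om$ is $o(1)|q(\om)|$. This is uniform in $\om$, as finitely many flow boxes cover the fibre. By \eqref{tangent}, $|\Re q|\le|q|/2$ on the circle when $x$ is near $0$. The integrand in \eqref{mean} is then at most $-|q|^2/2$, and so $q=0$.

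Thus $h=\beta\circ\Theta$, where $\Theta(x,\om)=(x,e^{i\alpha(x)}\om)$. Since $G_1h=0$, the vector $d\Theta(G_1)$ lies in $\ker d\beta=\R G_2$. Projecting to the base shows that $\om$ and $e^{i\alpha}\om$ are parallel. As $\alpha$ is small, $\alpha=0$. So $G_1$ is a multiple of $G_2$ with the same projection to the base, and hence $G_1=G_2$.
\end{proof}

\section{From local to global}

Up to parametrization, our geodesics are those of the Weyl connection
\[
\nabla^E_XY=\nabla_XY+E^\flat(X)Y+E^\flat(Y)X-g(X,Y)E .
\]
Equivalences preserve this connection. In this section $\exp$ denotes its exponential map, and $iv$ denotes the rotation of $v$ by $\pi/2$.

\subsection{Exposed points}
Call a point $p$ of a closed set $S$ \emph{exposed} if there is a smooth function $\varrho$ near $p$, with $\varrho(p)=0$ and $d\varrho(p)\ne0$, such that $\{\varrho\ge0\}$ contains $S$ near $p$ and is strictly convex at $p$.

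\begin{lemma}\label{exposed}
If $(M,g,E)$ is convex and non-trapping, then every nonempty closed set $S\subset M$ has an exposed point.
\end{lemma}

\begin{proof}
Call $K\subset M$ \emph{totally convex} if it contains every geodesic segment in $M$ whose endpoints lie in $K$. Let $K$ be the intersection of all closed totally convex subsets of $M$ that contain $S$. It is closed and totally convex. We show that $K$ has an exposed point, and that every exposed point of $K$ belongs to $S$. Since $S\subset K$, this proves the lemma.

\emph{The set $K$ has an exposed point.} Suppose it has none. Choose $\delta>0$ such that, for all $q\in M$, the map $\exp_q$ is a diffeomorphism on $\{|w|<\delta\}$ and its radial segments that end in $M$ lie in $M$. The second property holds for small $\delta$ because, by strict convexity, a defining function of $M$ has no local minimum along geodesics near $\p M$. For $q\in K$ and $|w|<\delta$ we then have
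\begin{equation}\label{star}
\exp_qw\in K\quad\Longrightarrow\quad\exp_q(tw)\in K\ \text{ for }0\le t\le1 .
\end{equation}

Call a unit vector $v$ at $q\in K$ \emph{supporting} if $\langle w,iv\rangle\ge0$ whenever $|w|<\delta$ and $\exp_qw\in K$. The supporting vectors form a closed set. By \eqref{star}, $v$ is supporting if some smooth function with gradient $iv$ at $q$ has a local minimum on $K$ at $q$. In particular supporting vectors exist: use the distance from a point of $N\setminus K$ close to $K$.

Let $v$ be supporting at $q$, and let $\gamma$ be its geodesic. Choose coordinates centred at $q$ in which the lines $x_2=\text{const}$ are geodesics, $\gamma$ is the $x_1$-axis, and $K\subset\{x_2\ge0\}$ near $q$. Geodesic graphs then satisfy $|x_2''|\le C_0|x_2'|$ wherever $|x_2'|\le1$, for some $C_0>0$.

We claim that $\gamma(t)\in K$ for all small $|t|$. If not, then by \eqref{star}, and after reflecting $x_1$ if necessary, $K\cap\{x_2=0\}\subset\{x_1\ge0\}$ near $q$. Take a small square $V=[-a,a]^2$ with $2C_0a<1$, and put
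\[
\varrho=x_2+\eta(x_1-2C_0x_1^2).
\]
On the compact set $K\cap\p V$, the function $x_2$ is nonnegative and can vanish only at $(a,0)$. At that point $x_1-2C_0x_1^2>0$. So $\varrho>0$ on $K\cap\p V$ for small $\eta>0$. Since $\varrho(q)=0$, the minimum of $\varrho$ on $K\cap V$ is attained at an interior point $p$ of $V$. A geodesic tangent to the level curve of $\varrho$ at $p$ has $|x_2'|\le3\eta$ there, and so
\[
\varrho''\le3C_0\eta-4C_0\eta<0 .
\]
Thus $p$ is exposed, contrary to our assumption. This proves the claim.

The function $x_2$ now shows that $\dot\gamma(t)$ is supporting for small $|t|$. So the set of times at which $\dot\gamma$ is supporting is both open and closed. Hence $\gamma$ stays in $K$ for all time, which contradicts non-trapping.

\emph{Exposed points of $K$ lie in $S$.} Suppose that $p\in K\setminus S$ is exposed by $\varrho$. Add a small positive multiple of $|x-p|^2$ to $\varrho$. Then there is a small closed ball $V$ about $p$, disjoint from $S$, in which the superlevel sets of $\varrho$ are strictly convex and $\varrho>0$ on $K\setminus\{p\}$.

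For small $c>0$, the cap $K_c=K\cap V\cap\{\varrho<c\}$ is open in $K$ and has closure in $\inte V$. A geodesic segment in $M$ with endpoints in $K\setminus K_c$ lies in $K$. If it met $K_c$, then $\varrho$ would have a local minimum along it inside $V$, contradicting strict convexity. So $K\setminus K_c$ is closed and totally convex, contains $S$, and omits $p$. This contradicts the definition of $K$.
\end{proof}

\subsection{The ray transforms}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Since $I_\A f=0$, integration along chords gives a solution of $(G+\A)u=f$ with $u|_{\p SM}=0$. Chords meet $\p M$ transversally, so $u$ is smooth over $\inte M$. Near each boundary point, \eqref{reach} shows that $u$ coincides with the solution given by Theorem~\ref{T4}(a). Thus $u$ is smooth on $SM$ and has degree $\le m-1$ near $\p M$.

Let $S\subset\inte M$ be the closure of the set of points over which $u$ does not have degree $\le m-1$. If $S$ is nonempty, it has an exposed point $p$, with function $\varrho$. Then $u$ has degree $\le m-1$ over $\{\varrho\le0\}$ near $p$. Corollary~\ref{degree}, applied to the domain $\{\varrho\ge0\}$, shows that $p\notin S$. So $S$ is empty, which proves Theorem~\ref{T1}.

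Theorem~\ref{T2} follows from Theorem~\ref{T1} by the argument given for Theorem~\ref{T4}(b).
\end{proof}

\subsection{Scattering rigidity}

\begin{proof}[Proof of Theorem~\ref{T3}]
Identify $\p SM_1$ with $\p SM_2$ by $\iota_*$. For $v\in SM_j$, let $e_j(v)\in\p SM_j$ be the vector at which the orbit of $v$ enters $M_j$, and let $t_j(v)$ be the time elapsed since then. Both are continuous, by strict convexity and non-trapping. The fibres of $e_j$ are the orbits in $SM_j$, and $e_j$ is a smooth submersion over $\inte M_j$.

A \emph{match} is an equivalence $\psi$ between relatively open subsets of $M_1$ and $M_2$ such that
\[
e_2\circ\psi_*=e_1,\qquad\text{where }\ \psi_*v=d\psi(v)/|d\psi(v)| .
\]

\emph{Step 1: matches are unique.} Let $\psi$ and $\psi'$ be matches defined at $x$. For $v\in S_xM_1$, the vectors $\psi_*v$ and $\psi'_*v$ lie on the same orbit. So $\psi'_*v=\phi_{T(v)}(\psi_*v)$, where $T(v)=t_2(\psi_*'v)-t_2(\psi_*v)$ is continuous in $v$. Reversibility gives $T(-v)=-T(v)$. Hence $T$ has a zero, and $\psi(x)=\psi'(x)$.

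The same argument applies to the inverses. Therefore all matches glue to a single match $\psi:O_1\to O_2$ between open sets $O_j\subset M_j$.

The equivalences given by Theorem~\ref{T4}(c) at boundary points are matches on small enough neighbourhoods. Indeed, they map orbits to orbits, $e_1=e_2$ on the boundary by hypothesis, and \eqref{reach} applies. So $\p M_j\subset O_j$.

Suppose that $S=M_1\setminus O_1$ is nonempty. Let $p\in\inte M_1$ be an exposed point of $S$, with function $\varrho$. Then $\psi$ is defined on $\{\varrho<0\}$ near $p$.

\emph{Step 2: $\psi$ is smooth up to $\varrho=0$.} Take a geodesic through $p$ transversal to $\{\varrho=0\}$. On it choose a point $q$ close to $p$ with $\varrho(q)<0$, and write $p=\exp_qw_0$. For $w$ near $w_0$, the function $\varrho$ increases along $\exp_q(tw)$, $0\le t\le1$. Since $\psi$ preserves the Weyl connections, for such $w$ we have
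\begin{equation}\label{affine}
\psi(\exp_qw)=\exp_{\psi(q)}(d\psi_qw)\qquad\text{whenever }\varrho(\exp_qw)<0 .
\end{equation}

The Weyl geodesic $\psi(\exp_q(tw_0))$, $0\le t<1$, lies in $M_2$, so it has finite length by non-trapping. Along a Weyl geodesic, the derivative of the logarithm of the speed with respect to arc length is bounded by $|E_2|$. So the speed is bounded, and this geodesic continues in $N_2$ past $t=1$. The right side of \eqref{affine} therefore defines a smooth map $\tilde\psi$ near $p$, which equals $\psi$ on $\{\varrho<0\}$.

The differential $d\psi$ intertwines the parallel transports along the two geodesics. Letting $t\to1$ shows that $d\tilde\psi_p$ is invertible. Also $\tilde\psi(p)\notin O_2$, since otherwise the continuity of $\psi^{-1}$ would give $p\in O_1$. In particular $\tilde\psi(p)\in\inte M_2$. By continuity, the identities that define an equivalence and the identity $e_2\circ\tilde\psi_*=e_1$ hold over $\{\varrho\le0\}$ near $p$.

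\emph{Step 3: continuation across $p$.} Near $p$ put $M_1'=\{\varrho\ge0\}$ and $M_2'=\tilde\psi(M_1')$. The two Weyl connections correspond at $p$, so $M_2'$ is strictly convex at $\tilde\psi(p)$.

In a small flow box over $\inte M_j$, the submersion $e_j$ separates the local orbits. So two distinct vectors of $\p SM_j'$ near a tangent vector are the end vectors of a short chord of $M_j'$ exactly when $e_j$ takes the same value on them. It follows that $M_1'$ and $M_2'$ have the same scattering relation for short chords, with boundary map $\tilde\psi|_{\p M_1'}$. By Theorem~\ref{T4}(c), this boundary map extends to an equivalence $\psi'$ from $M_1'$ to $M_2'$ near $p$.

The map that equals $\psi'$ on $\{\varrho\ge0\}$ and $\psi$ on $\{\varrho<0\}$ is continuous, and it is holomorphic off a smooth curve. It is therefore holomorphic near $p$, with nonzero derivative. It is an equivalence off that curve, and hence everywhere near $p$ by continuity. By \eqref{reach}, every orbit that passes near $p$ soon reaches $\{\varrho<0\}$ in one time direction. So this map is a match near $p$, which contradicts $p\in S$.

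Hence $O_1=M_1$, and by symmetry $O_2=M_2$. Finally, if $E_1=E_2=0$ then $d\lambda=0$. If moreover $\iota$ is an isometry, then $\lambda=0$ and $\psi$ is an isometry.
\end{proof}

\end{document}
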